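\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}} \newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}} \newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\begin{abstract}
  We prove that a typical real analytic nearly integrable Hamiltonian
  system with at least three degrees of freedom has uncountably many
  smooth invariant Lagrangian tori on which the flow is weak mixing.
  For these systems this answers a question of Kolmogorov.
\end{abstract}

\title[Invariant Tori with Continuous Spectrum]{Invariant Tori with
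  Continuous Spectrum in Typical Nearly Integrable Hamiltonian Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Kolmogorov showed in 1953 that an analytic flow on $\T^2$ with an
integral invariant and no fixed points is quasi-periodic for almost
every rotation number. He also pointed out that for exceptional
rotation numbers the spectrum can be continuous \cite{K53,KICM}.
Shklover later gave analytic examples \cite{Sh}. Much is now known
about such flows. Weak mixing is generic among smooth
reparameterizations of a Liouville linear flow \cite{F}. Mixed spectra
\cite{FKW} and unusual groups of eigenvalues \cite{GP} occur. Fayad
and Windsor proved that a special flow whose roof has regularly
decaying Fourier coefficients is either weak mixing or conjugate to a
linear flow \cite{FW}.

In all of this work the flow on the torus may be chosen freely.
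Kolmogorov wanted to know whether continuous spectrum on invariant
tori occurs in mechanics. It does not occur on the tori of an
integrable system, so he turned to perturbed systems. Arnold recounts
that this search was the origin of the theorem on the persistence of
invariant tori \cite{K54}, and that it failed in its first purpose
\cite{A1,A2}. The tori that Kolmogorov found are quasi-periodic. The
question whether a typical nearly integrable system also has tori with
continuous spectrum was left open.

The closest earlier result that we know is due to Knill \cite{Kn}: an
analytic system with a KAM torus can be perturbed so as to have a weak
mixing torus. The perturbation is designed for this purpose, and the
argument does not show that the torus survives a further perturbation.

We answer the question positively in three or more degrees of freedom.
The Hamiltonians are analytic, and ``typical'' may be understood in
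the sense of category or of measure. The main step is a dichotomy for
one fixed Hamiltonian. Near a KAM torus with indefinite torsion and a
generic third order term, either some resonant torus has survived
intact or there are weak mixing tori. An argument going back to
Poincar\'e shows that the first possibility is exceptional.

For special flows, weak mixing is caused by Fourier coefficients that
are large compared with a small divisor \cite{FW}. In a Hamiltonian
system the same coefficients tend to destroy the torus. We use
resonances in directions where the torsion vanishes. These shear the
flow long before they break the torus. That indefinite torsion permits
skew product behavior was observed, in examples, by Herman \cite{H}.
Our category argument is in the spirit of \cite{FH} and \cite{F}, but
it takes place among the invariant tori of a single system.

\section{A Weak Mixing Dichotomy for Invariant Tori}

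Throughout, $n\geq3$ and $H$ is a real analytic Hamiltonian on a real
analytic symplectic manifold of dimension $2n$. A \emph{weak mixing
  torus} is a $C^\infty$ embedded invariant Lagrangian torus on which
the flow is uniquely ergodic, preserves a positive $C^\infty$ density,
and is weak mixing.

A \emph{chart} for a torus $\cT$ is a system of analytic symplectic
coordinates $(x,y)\in\T^n\times\R^n$ near $\cT=\{y=0\}$ in which
\begin{equation}\label{eq:chart}
  H=c+\omega\cdot y+\tfrac12A(x)y\cdot y+O(|y|^3).
\end{equation}
The flow on $\cT$ is then $x\mapsto x+t\omega$, and we call
$x\mapsto(x,0)$ a \emph{linearizing parameterization}.

We call $\cT$ a \emph{resonant torus} if $\omega$ is Diophantine
modulo a primitive vector $k\in\Z^n$ (see Section \ref{sec:arith}),
and the average of $A(x)$ over each invariant subtorus
$\{k\cdot x=\text{const}\}$ is invertible. We call $\cT$ a \emph{KAM
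  torus} if $\omega$ is Diophantine. In this case Birkhoff's procedure
gives, for every $d$, a chart in which $H=N(y)+O(|y|^{d+1})$ with $N$
a polynomial. Increasing $d$ does not change the terms of $N$ already
found.

To a function $N$ and a point $y$ we associate
\[
  \omega=\nabla N(y),\quad A=D^2N(y),\quad v=A^{-1}\omega,\quad
  B=D^3N(y)(v,\cdot,\cdot).
\]
Thus $A$ is the torsion, and $B$ is its rate of change when the
frequency is rescaled. A \emph{null vector} is a vector $\xi\neq0$
with $\omega\cdot\xi=0$ and $A\xi\cdot\xi=0$. Consider the conditions
\begin{enumerate}
\item[{[H1]}] $\omega\neq0$ and $A$ is invertible,
\item[{[H2]}] the restriction of the quadratic form $A$ to
  $\omega^\perp$ is nondegenerate and indefinite,
\item[{[H3]}] the null vectors with $B(\xi,\xi)\neq0$ span
  $\omega^\perp$.
\end{enumerate}
Under [H2], $\omega$ and $A\xi$ are linearly independent for every
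null vector $\xi$. Null vectors therefore continue smoothly when
$\omega$ and $A$ are perturbed, and the three conditions are open. A
KAM torus is \emph{admissible} if its Birkhoff polynomial satisfies
them at $y=0$.

\begin{thm}\label{thm:dich}
  Let $\cT$ be an admissible KAM torus of $H$. Then every $C^\infty$
  neighborhood of $\cT$ contains at least one of the following:
  \begin{enumerate}
  \item uncountably many weak mixing tori,
  \item a resonant torus.
  \end{enumerate}
\end{thm}

\subsection{Typical Systems}
Let $U\subset\R^n$ be a ball, and fix a bounded complex neighborhood
of $\T^n\times\overline U$. Let $\cB$ be the Banach space of functions
that are holomorphic there, continuous up to the boundary, and real at
real points. Let $\cB_0\subset\cB$ consist of the functions of $x$
alone.

A subset of a Banach space is \emph{negligible} if it is covered by
countably many closed sets, each of which has Lebesgue measure zero in
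every translate of some finite dimensional subspace. The complement of
a negligible set is both residual and prevalent \cite{HSY}.

An analytic function $h$ on $U$ is \emph{nondegenerate} if at some
point either it satisfies [H1]--[H3], or it satisfies [H1] and is
quasi-convex, meaning that $A$ is definite on $\omega^\perp$. This is
an open and dense condition on the $3$-jet of $h$ at one point.

\begin{thm}\label{thm:typ}
  Let $h$ be nondegenerate. For every $f$ outside a negligible subset
  of $\cB$, and for all sufficiently small $\eps>0$, the Hamiltonian
  \[
    h(y)+\eps f(x,y)
  \]
  has uncountably many weak mixing tori. If $h$ satisfies {\rm
    [H1]--[H3]} at $y^0$, they can be chosen to converge to
  $\{y=y^0\}$ in the $C^\infty$ topology as $\eps\to0$.
\end{thm}

\subsection{Example}
The result holds within the class of classical mechanical systems.

\begin{thm}\label{thm:pot}
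  For every potential $f$ outside a negligible subset of $\cB_0$, the
  Hamiltonian $\frac12|y|^2+f(x)$ on $\T^n\times\R^n$ has uncountably
  many weak mixing tori above any given energy.
\end{thm}

\section{The Tools}

We use Euclidean norms and write
\[
  e_m(x)=e^{2\pi im\cdot x},\qquad D(s,r)=\{|\im x|<s,\ |y|<r\}.
\]
Fourier coefficients in $x$ are denoted by $\widehat R_m$. Once $k$ is
fixed, $\overline R(\theta,y)$ is the average of $R$ over
$\{k\cdot x=\theta\}$. Our estimates concern families in which a
number $r$ tends to $0$. We write $X\lesssim Y$, or $X=\tO(Y)$, if
$|X|\leq r^{-o(1)}|Y|$.

\subsection{Arithmetic}\label{sec:arith}
A vector $\omega$ is \emph{$\gamma$-Diophantine} if
$|m\cdot\omega|\geq\gamma|m|^{-n-1}$ for all $m\in\Z^n\setminus\{0\}$.
For a primitive $k\in\Z^n$, it is \emph{$\gamma$-Diophantine modulo
  $k$} if $k\cdot\omega=0$ and this inequality holds for all
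$m\notin\Z k$. In the definition of a KAM torus any Diophantine
exponent may be used.

\begin{lem}\label{lem:dio}
  There is $c=c(n)>0$ such that every ball of radius $\rho$ in $\R^n$
  contains a $c\rho$-Diophantine vector, and every ball of radius
  $\rho$ in $k^\perp$ contains a vector that is
  $c\rho/|k|$-Diophantine modulo $k$.
\end{lem}

\begin{proof}
  The projection of $m\notin\Z k$ to $k^\perp$ has length
  $|m\wedge k|/|k|\geq1/|k|$. The condition for $m$ therefore removes
  a slab of width at most $2\gamma|k||m|^{-n-1}$. Summing over $m$
  proves the second claim. The first is proved in the same way.
\end{proof}

\subsection{Normal Forms}
We use Kolmogorov's theorem in the following form.

\begin{lem}\label{lem:KAM}
  For every $p$ there is $b=b(n,p)$ with the following property. Let
  $0<\rho\leq\frac12$ and let $H=N(y)+R(x,y)$ be real analytic on
  $D(\rho,\rho)$. Suppose that $\nabla N(0)$ is $\rho$-Diophantine and
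  \[
    |N|\leq1/\rho,\qquad|D^2N(0)^{-1}|\leq1/\rho,\qquad|R|\leq\rho^b.
  \]
  Then $H$ has a KAM torus with frequency $\nabla N(0)$. It has a
  linearizing parameterization that is $\rho$-close to $x\mapsto(x,0)$
  in $C^p$, and the $3$-jet at $0$ of its Birkhoff polynomial is
  $\rho$-close to that of $N$.
\end{lem}

This is the theorem of \cite{K54} followed by two steps of Birkhoff
normalization. For proofs with estimates see \cite{BGGS,C}. All that
we use about the estimates is their polynomial dependence on the data.

The next lemma is a variant of resonant averaging (compare \cite{P}).
It also removes the part of the resonant term that vanishes on the
resonant hypersurface.

\begin{lem}\label{lem:av}
  Let $H=N(y)+R(x,y)$ be real analytic on $D(s,r)$, with
  $|R|\leq r^{10}$. Suppose that $s$, $1/s$, $A(0)^{-1}$, and the
  derivatives of $N$ of orders one to four are bounded by a fixed
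  constant. Suppose that $\nabla N(0)$ is $\gamma$-Diophantine modulo
  $k$, with $|k|+1/\gamma\lesssim1$. Put $\ell=\log(1/r)$, let $\zeta$
  be the unit vector along $A(0)k$, and let $\pi y$ be the point of
  $y+\C\zeta$ near $0$ at which $k\cdot\nabla N=0$.

  For small $r$ there is a real analytic symplectic embedding $\Phi$
  of $D(s-1/\ell,r/2)$ with $\Phi-\mathrm{id}\lesssim r^8$ and
  \[
    H\circ\Phi=N_+(y)+V(k\cdot x,y)+R_+(x,y),\qquad|R_+|\leq r^{\ell^2}.
  \]
  Here $V(\theta,y)$ has mean zero in $\theta$, it is constant in the
  direction $\zeta$, and
  \[
    N_+=N+\widehat R_0+\tO(r^{18}),\qquad
    V(\theta,y)=(\overline R-\widehat R_0)(\theta,\pi y)+\tO(r^{18}).
  \]
\end{lem}

\begin{proof}
  We make $\lceil\ell^2\rceil$ steps. Each reduces the width of the
  strip by $\ell^{-3}/2$ and the radius by $r\ell^{-2}/4$. The
  hypersurface $\{k\cdot\nabla N=0\}$ is orthogonal to $\zeta$ at $0$,
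  so $|\pi y|\leq|y|+O(r^2)$.

  Before a step we have $H=N+G+P$, where $G\lesssim r^{10}$ is the sum
  of a function of $y$ and a function of the same type as $V$. At
  first $G=0$ and $P=R$. Define a trigonometric polynomial $\chi$ by
  setting, for $0<|m|\leq\ell^5$,
  \[
    2\pi i\,(m\cdot\nabla N)\,\widehat\chi_m=
    \begin{cases}
      \widehat P_m&\text{if }m\notin\Z k,\\
      \widehat P_m-\widehat P_m\circ\pi&\text{if }m\in\Z k.
    \end{cases}
  \]
  In the first case the divisor has modulus at least
  $\gamma\ell^{-5n-5}-O(\ell^5r)\geq r^{o(1)}$. In the second case the
  right side vanishes where the divisor does, and the quotient is
  bounded by a constant times the derivative of $\widehat P_m$. Hence
  $\chi\lesssim|P|/r$, where $|P|$ is the supremum norm. The time one
  map of $\chi$ is within $\tO(|P|/r^2)$ of the identity.

  Apply this map, and add to $G$ the mean $\widehat P_0$ and the terms
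  $(\widehat P_m\circ\pi)e_m$ left over above. The new remainder has
  two parts. The modes with $|m|>\ell^5$ contribute less than
  $r^8|P|$. The rest consists of Poisson brackets of $\chi$ with $G$,
  $P$ and $\nabla N\cdot\partial_x\chi$, integrated along the flow of
  $\chi$. By Cauchy's estimates these are $\tO(r^{10}|P|/r^2)$. So
  each step multiplies the remainder by $\tO(r^8)$, and the lemma
  follows.
\end{proof}

\subsection{Analytical Estimates}

\begin{lem}\label{lem:had}
  {\rm(a)} Let $g(\theta,y)$ be holomorphic and bounded by $1$ for
  $|\im\theta|<M$, $|y|<M$. Suppose $|g|\leq\mu$ at real points with
  $|y|\leq1$. Then, for fixed $C$ and $M\to\infty$, we have
  $|g|\leq\mu^{1-o(1)}$ for $|\im\theta|\leq1$, $|y|\leq C$.

  {\rm(b)} For a holomorphic function $g(x,y)$, the logarithm of the
  maximum of $|g|$ over $\{|\im x|\leq s,\ |y|\leq r\}$ is a convex
  function of $(s,\log r)$.
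\end{lem}

\begin{proof}
  For (a), apply the two constants theorem in one variable at a time.
  The harmonic measure of a fixed segment in a disc of radius $M$,
  seen from a bounded set, tends to $1$. For (b), apply the three
  lines theorem to the functions $z\mapsto g(x+izu,e^{cz}y)$ with $u$
  and $c$ real.
\end{proof}

\begin{lem}\label{lem:osc}
  Let $L\to\infty$, and let $\psi=\psi_L$ be real analytic on $\T$.
  Suppose that $|\psi''|\leq L^{1+o(1)}$ for
  $|\im\theta|\leq\frac14$, and that
  $\max_\T|\psi''|\geq L^{1-o(1)}$. Then the Fourier coefficients of
  $e^{2\pi i\psi}$ tend to $0$ uniformly.
\end{lem}

\begin{proof}
  By symmetry and the maximum principle, the lower bound also holds at
  a point $z$ with $\im z=\frac18$. In the annulus
  $0<\im\theta<\frac14$, the harmonic measure seen from $z$ dominates
  a fixed multiple of Lebesgue measure on $\T$. Since $\log|\psi''|$
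  is subharmonic, $|\psi''|\geq L^{3/4}$ on $\T$ outside a set of
  measure $o(1)$.

  Divide $\T$ into equal intervals of length about $L^{-1/3}$. Those
  contained in the exceptional set have total length $o(1)$. On each
  of the others $|\psi''|\geq L^{3/4}/2$, because
  $|\psi'''|\leq L^{1+o(1)}$. By van der Corput's second derivative
  test, the integral of $e^{2\pi i(\psi-l\theta)}$ over such an
  interval is $O(L^{-3/8})=o(L^{-1/3})$, uniformly in $l$.
\end{proof}

\section{The Structure of the Proof}

We first describe the mechanism informally. Perturb $N(y)$ by
$\kappa\cos(2\pi k\cdot x)$ and consider a torus with
$k\cdot\omega=\delta$. To first order, and ignoring powers of $|k|$,
the torus moves by $\kappa/\delta$. Its linearizing parameterization
is sheared in the direction $Ak$ by $\kappa/\delta^2$. Its invariant
density changes by $(Ak\cdot k)\kappa/\delta^2$. If $k$ is almost a
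null vector, the shear can be large while the other two quantities are
small. The next proposition makes this precise.

\begin{prop}\label{prop:key}
  Let $\Psi_0$ be the linearizing parameterization of an admissible
  torus, and suppose that $\Psi_0$ is not a $C^\infty$ limit of
  parameterizations of resonant tori. Let $m\in\Z^n\setminus\{0\}$.
  Then for small $\tau>0$ there are embeddings $\Psi_\tau$ and
  diffeomorphisms $\phi_\tau(x)=x+u_\tau(k_\tau\cdot x)$ of $\T^n$
  such that, as $\tau\to0$,
  \begin{enumerate}
  \item[(a)] $\Psi_\tau\circ\phi_\tau^{-1}$ is a linearizing
    parameterization of an admissible torus,
  \item[(b)] $|k_\tau|\to\infty$, and $\Psi_\tau\to\Psi_0$ and
    $\det D\phi_\tau\to1$ in $C^\infty$,
  \item[(c)] the Fourier coefficients of $e_m\circ\phi_\tau^{-1}$ tend
    to $0$ uniformly.
  \end{enumerate}
\end{prop}

The difficulty is that we have no lower bound for the resonant terms
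of $H$. In Section \ref{sec:red} we try to construct a resonant torus
by an iteration. When the iteration fails, it leaves us with a
resonant term that is far larger than the remainder. In Section
\ref{sec:shear} we use this term to prove Proposition \ref{prop:key}.
Section \ref{sec:wm} deduces Theorem \ref{thm:dich}, and Section
\ref{sec:typ} proves Theorems \ref{thm:typ} and \ref{thm:pot}.

\section{Preliminary Reduction}\label{sec:red}

\subsection{The Choice of the Resonance}
The Birkhoff charts of all orders can be defined on a strip of the
same width $2s_0$, and their jets along the torus stabilize. Let the
order $d=d(\tau)$ tend to infinity so slowly that the following hold.
On $D(2s_0,2\tau)$ we have $|H-N|\leq\tau^d$, and the derivatives of
$N$ up to order four are bounded independently of $\tau$. Moreover,
for tori in this domain, $C^\infty$ convergence to $\Psi_0$ may be
checked in these charts.

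Choose a unit null vector $\xi$ at $y=0$ with $B(\xi,\xi)\neq0$. If
$m$ is not parallel to $v$, then $Am$ is not parallel to $\omega$, and
by [H3] we can also require $m\cdot A\xi\neq0$. Continue $\xi$
smoothly to a null vector $\xi(\tau)$ at the point $\tau\xi$. We claim
that
\begin{equation}\label{eq:mA}
  |m\cdot A(\tau\xi)\,\xi(\tau)|\geq c\tau
\end{equation}
for some $c>0$ and all small $\tau$. Only the case where $m$ is
parallel to $v$ needs proof. Differentiating
$\nabla N(\tau\xi)\cdot\xi(\tau)=0$ gives
$\omega\cdot\xi'(0)=-A\xi\cdot\xi=0$. The derivative of
$v\cdot A(\tau\xi)\xi(\tau)$ at $0$ is therefore
$B(\xi,\xi)+\omega\cdot\xi'(0)=B(\xi,\xi)\neq0$. This proves
\eqref{eq:mA}.

Take two nonparallel integer vectors at bounded distance from
$\tau^{-2}\xi(\tau)$, and divide each by the greatest common divisor
of its entries. The angle between them is $O(\tau^2)$, so one of them,
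which we call $k$, satisfies $c/\tau\leq|k|\leq C/\tau^2$. By Lemma
\ref{lem:dio} there is $\omega_1=\nabla N(\tau\xi)+O(\tau^2)$ that is
$c\tau^4$-Diophantine modulo $k$.

A \emph{center} of $N$ is a point $y$ such that, for some $\lambda$
near $1$,
\[
  \nabla N(y)=\lambda\omega_1,\qquad|k|^{-2}A(y)k\cdot k=0.
\]
As $\tau\to0$, the linearization of this system in $(y,\lambda)$ tends
to
\[
  A\dot y-\dot\lambda\omega=0,\qquad D^3N(\dot y,\xi,\xi)=0.
\]
This has only the zero solution, since $B(\xi,\xi)\neq0$. So the
inverse function theorem applies with uniform constants. There is a
center $y_0=\tau\xi+O(\tau^2)$, and a $C^4$ small change of $N$ moves
it by at most a constant times the $C^2$ size of the change.

\subsection{The Iteration}
A \emph{frame} is a system of real analytic symplectic coordinates on
some $D(s,r)$ in which $H=N+R$, $|R|\leq r^{10}$, and $0$ is a center
of $N$. Translating $y_0$ to the origin gives a first frame, with
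$s=2s_0$ and $r=r_0=\tau^{d/10}$. For $r\leq r_0$, every fixed power
of $1/\tau$ or of $\log(1/r)$ is $\lesssim1$, uniformly as $\tau\to0$.

Given a frame, apply Lemma \ref{lem:av}. On a smaller ball this
changes $N$ by $\tO(r^6)$ in $C^4$, and it moves the center by
$\tO(r^8)$. Translate the new center to the origin. We obtain
\begin{equation}\label{eq:nf}
  H=N(y)+V(k\cdot x,y)+R_+,\qquad|V|\leq r^{9.9},\quad
  |R_+|\leq r^{\ell^2}
\end{equation}
on $D(s-1/\ell,r/4)$. Let $\mu(\rho)$ be the maximum of $|V|$ over
real $\theta$ and real $y$ with $|y|\leq\rho$. We \emph{stop} if
\begin{equation}\label{eq:stop}
  \mu(r^\ell)>r^{13\ell}.
\end{equation}

Suppose that we do not stop. By Lemma \ref{lem:had}(a),
$|V|\leq r^{12\ell}$ for real $x$ and complex $y$ with
$|y|\leq r^\ell$. Interpolate between this bound and \eqref{eq:nf} by
Lemma \ref{lem:had}(b), with weights $1/\ell$ and $1-1/\ell$. This
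gives $|V|\leq r^{21}$ on $D(s_+,r_+)$, where
\[
  s_+=(1-1/\ell)(s-1/\ell),\qquad r_+=r^2/4.
\]
Thus $|V+R_+|\leq r_+^{10}$, and we have a new frame.

The number $\ell$ at least doubles from one frame to the next, so $s$
stays above $s_0$. The change of coordinates between consecutive
frames is within $r^7$ of the identity, and on the new domain its
derivative is within $r^5$ of the identity. The total change of
coordinates from the first frame is therefore $O(r_0^7)$, and the
total change in the derivatives of $N$ up to order four is $O(r_0^5)$.
In particular, the hypotheses of Lemma \ref{lem:av} persist.

Suppose that we never stop. Then the zero sections of the frames
converge uniformly on $|\im x|<s_0$. The limit is a linearizing
parameterization of an analytic invariant Lagrangian torus with
frequency $\lambda\omega_1$. In the first frame it has the form
$x\mapsto(g(x),w(x))$, with $g-\mathrm{id}$ and $w$ of size
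$O(r_0^7)$. The map
\[
  (x,y)\mapsto\bigl(g(x),\,w(x)+Dg(x)^{-T}y\bigr)
\]
is a chart for this torus, in which $A(x)$ is uniformly close to the
invertible matrix $A$. So the torus is resonant. These tori converge
to $\Psi_0$ as $\tau\to0$. Under the hypothesis of Proposition
\ref{prop:key}, the iteration must therefore stop for all small
$\tau$.

\begin{lem}\label{lem:stop}
  In the coordinates \eqref{eq:nf} at which the iteration stops, there
  are a new radius $r\leq r_0$, a number $\kappa\in[r^{13},r^9]$, and
  a real point $y^*=O(r)$ such that
  \begin{enumerate}
  \item $k\cdot\nabla N(y^*)=0$ and $\max_\T|V(\cdot,y^*)|=\kappa$,
  \item $V\lesssim\kappa$ and $A(y)k\cdot k\lesssim r$ for
    $|\im\theta|\leq1$ and $|y-y^*|\leq2r$,
  \item $R_+=O(r^b)$ for every fixed $b$,
  \item $1\lesssim m\cdot A(y^*)k$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $r_1$ be the radius of the last frame and $\ell=\log(1/r_1)$.
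  Let $r$ be the smallest number $\geq r_1^\ell$ with
  $\mu(r)\leq r^9$, and put $\kappa=\mu(r)$. By \eqref{eq:nf},
  $r\leq r_1^{1.1}$. Either $\kappa=r^9$, or $r=r_1^\ell$ and
  $\kappa>r^{13}$ by \eqref{eq:stop}.

  Take a real point where the maximum $\kappa$ is attained, and move
  it in the direction $\zeta$ until it meets $\{k\cdot\nabla N=0\}$.
  It moves by $O(r)$ and $V$ does not change. This gives (1). The
  function $V$ is bounded by $1$ for $|\im\theta|<s_0|k|$ and
  $|y|<r_1/4$. Since $|k|\to\infty$ and $r_1/r\to\infty$, Lemma
  \ref{lem:had}(a) gives $V\lesssim\kappa$. The other part of (2)
  holds because $0$ is a center. For (3), note that
  $|R_+|\leq r_1^{\ell^2}\leq r^\ell$. Finally, (4) follows from
  \eqref{eq:mA}, since the direction of $k$, the point, and the
  Hessian have all changed by $O(\tau^2)$.
\end{proof}

\section{Shearing Along a Single Resonance}\label{sec:shear}

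We keep the notation of Lemma \ref{lem:stop}, and $\lesssim$ now
refers to the new $r$. Put
\[
  \delta(y)=k\cdot\nabla N(y),\quad\eta(y)=A(y)k\cdot k,\quad
  L=r^{-1/5},\quad\delta_0=(\kappa/L)^{1/2}.
\]
Then $\kappa=L\delta_0^2$, $r^7\leq\delta_0\leq r^4$, and
$\nabla\delta=Ak$.

\subsection{Action-Angle Variables}
The Hamiltonian $N+V$ is integrable. On the complex domain
\begin{equation}\label{eq:dom}
  |\im\theta|<1,\qquad|I-y^*|<r,\qquad|\delta(I)|>\delta_0/4,
\end{equation}
we look for $J(\theta,I)$, of mean zero in $\theta$, and $Z(I)$ such
that
\[
  N(I+Jk)+V(\theta,I+Jk)=N(I)+Z(I).
\]
This equation can be written as
\[
  \delta J+V(\theta,I)+\tfrac12\eta J^2+E=Z,\qquad
  E\lesssim|J|^3+\kappa|J|/r.
\]
Its mean determines $Z$. What remains is a fixed point problem for $J$
in a ball of radius $\tO(L\delta_0)$, with Lipschitz constant
$\tO(rL)$. The contraction principle gives a real analytic solution
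with
\begin{equation}\label{eq:JZ}
  J=-\frac V\delta+\tO(rL^2\delta_0),\qquad
  Z=\frac Q{\delta^2}+\tO(r^2L^3\delta_0^2).
\end{equation}
Here $Q=\frac12\eta\int_\T V^2\,d\theta$ is holomorphic on the whole
ball $|I-y^*|<r$, and $Q\lesssim rL^2\delta_0^4$.

Let $S$ and $F$ be the primitives of $J$ and $V$ in $\theta$ with mean
zero. The generating function $x\cdot I+S(k\cdot x,I)$ defines new
variables $(\phi,I)$ by
\[
  y=I+Jk,\qquad\phi=x+u(k\cdot x,I),\qquad u=\partial_IS.
\]
We work at distance $O(\delta_0)$ from $y^*$, where
$|\delta|\geq\delta_0/2$. There a derivative in $I$ of a function on
\eqref{eq:dom} costs a factor $\tO(1/\delta_0)$, while a derivative of
$F$ or $Q$ costs only $\tO(1/r)$. Hence
\begin{equation}\label{eq:shear}
  u=\frac F{\delta^2}\,Ak+\tO(rL^2),\qquad
  k\cdot u=\frac{\eta F}{\delta^2}+\tO(rL^2)\lesssim rL^2.
\end{equation}
The Jacobian of $x\mapsto\phi$ is $1+k\cdot\partial_\theta u$. So this
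map is a diffeomorphism, and its Jacobian tends to $1$ in $C^\infty$.
The change of variables $(\phi,I)\mapsto(x,y)$ is holomorphic and
bounded for $|\im\phi|<r$ and $I$ in a ball of radius $r\delta_0$
about a real point of our region with $|\delta|\geq 3\delta_0/4$. In
the new variables
\[
  H=N'(I)+O(r^b)\quad\text{for every fixed }b,\qquad N'=N+Z.
\]

\subsection{The New Torus Is Admissible}
Denote the quantities associated with $N'$ by primes. From
\eqref{eq:JZ},
\begin{equation}\label{eq:DZ}
  \nabla Z\lesssim rL^2\delta_0,\qquad D^2Z\lesssim rL^2,\qquad
  D^3Z\lesssim rL^2/\delta_0.
\end{equation}
Thus $N'$ satisfies [H1] and [H2]. For $j=0,\dots,n-1$, consider the
point of $y^*+\R\zeta$ where $\delta=2^j\delta_0$. By Lemma
\ref{lem:dio}, within $\delta_0^2$ of it there is a real point $I_j$
at which $\nabla N'$ is $c\delta_0^2$-Diophantine. The third
derivative of $Z$ need not be small, so [H3] requires an argument.

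\begin{lem}\label{lem:H3}
  For some $j$, the function $N'$ satisfies {\rm[H3]} at $I_j$.
\end{lem}

\begin{proof}
  Regard $v=A^{-1}\nabla N$ as a vector field. Its first two
  derivatives are bounded. Its flow for complex time $z$ multiplies
  $\nabla N$, and hence $\delta$, by $e^z$. Points near $I_j$
  therefore stay in \eqref{eq:dom} for $|z|\leq cr$, and the
  derivative $\partial_v$ costs only $O(1/r)$. By \eqref{eq:JZ},
  \begin{equation}\label{eq:vZ}
    \partial_vZ=\frac{Q_1}{\delta^2}+\tO(rL^3\delta_0^2),\qquad
    Q_1=\partial_vQ-2Q\lesssim L^2\delta_0^4.
  \end{equation}
  Differentiating once and using \eqref{eq:DZ} gives
  $D^2Z\,v\lesssim L^2\delta_0$. So
  $A'v=\omega'+\tO(L^2\delta_0)$, and $v'-v\lesssim L^2\delta_0$.
  Replacing $v'$ by $v$ in the definition of $B'$ therefore causes an
  error $\tO(rL^4)$. Also, $D^3Z(v,\cdot,\cdot)$ differs from
  $D^2(\partial_vZ)$ by $\tO(rL^2)$. Differentiating \eqref{eq:vZ}
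  twice, we obtain
  \[
    B'(I_j)=B(y^*)+16^{-j}\,\frac{6Q_1(y^*)}{\delta_0^4}\,
    A(y^*)k\otimes A(y^*)k+\tO(rL^4).
  \]
  The middle term is $\tO(L^2)$, and $rL^4=r^{1/5}$.

  Let $\xi_1,\dots,\xi_{n-1}$ be a basis of null vectors for the
  original torus with $\beta_i=B(\xi_i,\xi_i)\neq0$. Continue them to
  null vectors $\xi_i^*$ of $N$ at $y^*$, and then to null vectors
  $\xi_i'=\xi_i^*+\tO(rL^2)$ of $N'$ at $I_j$. Then
  \[
    B'(\xi_i',\xi_i')=\beta_i+16^{-j}c_i+o(1),
  \]
  where $c_i$ does not depend on $j$. For each $i$, the inequality
  $|\beta_i+16^{-j}c_i|<|\beta_i|/2$ holds for at most one $j$. There
  are $n$ values of $j$ and only $n-1$ values of $i$.
\end{proof}

Fix this $j$. Apply Lemma \ref{lem:KAM} at $I_j$, with $\rho$ a large
power of $\delta_0$. By \eqref{eq:DZ}, a change of size $\rho$ in the
$3$-jet of $N'$ changes the numbers $B'(\xi_i',\xi_i')$ by $o(1)$. The
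resulting KAM torus is therefore admissible.

\subsection{Proof of Proposition \ref{prop:key}}
Put $\phi_\tau(x)=x+u(k\cdot x,I_j)$. Let $\Psi_\tau$ be the
linearizing parameterization of the new torus composed with
$\phi_\tau$. Then (a) holds.

For (b), only the convergence of $\Psi_\tau$ remains. Consider the
graph $x\mapsto(x,I_j+Jk)$, expressed in the first frame. It is within
$O(r_0)$ of the zero section on the strip $|\im x|<1/|k|$. Since
$r_0|k|^p\to0$ for every $p$, it converges to $\Psi_0$ in $C^\infty$.
The $C^p$ norms of $\phi_\tau$ and of all our changes of variables are
bounded by powers of $1/\delta_0$. So $\Psi_\tau$ is $C^p$ close to
this graph if the exponent defining $\rho$ is large enough. By Lemma
\ref{lem:stop}(3) we may let both $p$ and this exponent tend slowly to
infinity. This proves (b).

For (c), let $\vartheta=k\cdot\phi$. By \eqref{eq:shear}, $\theta$ is
a holomorphic function of $\vartheta$ for $|\im\vartheta|\leq\frac12$,
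and $\theta=\vartheta+\tO(rL^2)$. Hence
$e_m\circ\phi_\tau^{-1}(\phi)=e_m(\phi)\,e^{-2\pi i\psi(\vartheta)}$,
where
\[
  \psi(\vartheta)=\frac{m\cdot A(y^*)k}{4^j\delta_0^2}\,
  F(\vartheta,y^*)+\tO(rL^3).
\]
We have $\partial_\theta^2F=\partial_\theta V$. Since $V(\cdot,y^*)$
has mean zero and maximum modulus $\kappa=L\delta_0^2$, the maximum
modulus of its derivative is at least $\kappa$. By parts (2) and (4)
of Lemma \ref{lem:stop}, the function $-\psi$ satisfies the hypotheses
of Lemma \ref{lem:osc}. This proves (c). \qed

\section{Proof of Weak Mixing}\label{sec:wm}

We prove Theorem \ref{thm:dich}. Let $\cU$ be an open set of
$C^\infty$ embeddings of $\T^n$ that contains a parameterization of
$\cT$ but no parameterization of a resonant torus. Let $\cX_0$ be the
set of pairs $(\Psi,\sigma)$, where $\Psi\in\cU$ parameterizes an
admissible torus and $\sigma$ is the density of the invariant
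probability measure in this parameterization. Let $\cX$ be the closure
of $\cX_0$ in $\cU\times C^\infty(\T^n,(0,\infty))$.

The space $\cX$ is Polish and nonempty. Each of its points gives an
invariant Lagrangian torus of $H$, and thus a flow $T^t$ on $\T^n$
preserving $\sigma\,dx$. This flow depends continuously on the point.

Let $f$ be continuous on $\T^n$ with $|f|\leq1$. Put
$f_0=f-\int f\sigma\,dx$, and let $\Theta_f(\Psi,\sigma)$ be the sum
of the squares of the atoms of the spectral measure of $f_0$. By
Wiener's lemma and the positivity of the Fej\'er kernel,
\[
  \Theta_f=\inf_{M>0}\frac1M\int_{-M}^M\Bigl(1-\frac{|t|}M\Bigr)
  \Bigl|\int f_0\circ T^t\;\overline{f_0}\,\sigma\,dx\Bigr|^2dt.
\]
So $\Theta_f$ is upper semicontinuous, and its points of continuity
form a residual subset of $\cX$.

\begin{lem}\label{lem:drop}
  At every point of $\cX_0$, the lower limit of $\Theta_f$ is at most
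  $\Theta_f-\Theta_f^2$.
\end{lem}

\begin{proof}
  Write $\Psi=\Psi_0\circ g$, where $\Psi_0$ is linearizing and $g$ is
  a diffeomorphism. Then $\sigma=|\det Dg|$. Write
  $f_0\circ g^{-1}=\sum a_qe_q$, so that $\Theta_f=\sum|a_q|^4$. Since
  $\sum|a_q|^2\leq1$, there is $m\neq0$ with $|a_m|^2\geq\Theta_f$.
  Apply Proposition \ref{prop:key} to this $m$. The pairs
  \[
    \bigl(\Psi_\tau\circ g,\ |\det D(\phi_\tau\circ g)|\bigr)
  \]
  belong to $\cX_0$ and converge to $(\Psi,\sigma)$. At these pairs
  $\Theta_f$ is at most the sum of the fourth powers of the moduli of
  the Fourier coefficients of $\sum a_q\,e_q\circ\phi_\tau^{-1}$.

  The function $e_q\circ\phi_\tau^{-1}$ has norm one, and its
  frequencies lie in $q+\Z k_\tau$. For $q$ in a fixed finite set and
  small $\tau$, these cosets are distinct. Each such $q$ then
  contributes at most $|a_q|^4$, and by (c) the term $q=m$ contributes
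  $o(1)$. By (b), the tail of the series is uniformly small in $L^2$,
  so its Fourier coefficients are uniformly small in $\ell^4$. The
  upper limit of $\Theta_f$ along our pairs is therefore at most
  $\Theta_f-|a_m|^4$.
\end{proof}

Since $\cX_0$ is dense, Lemma \ref{lem:drop} shows that $\Theta_f$
vanishes at each of its points of continuity. Letting $f$ run through
a countable dense set, we find that $T^t$ is weak mixing on a residual
subset of $\cX$.

Unique ergodicity holds on $\cX_0$. It is a $G_\delta$ condition,
because it says that for each $f$ in our countable set and each $j$,
some time average of $f_0$ is uniformly smaller than $1/j$. So a
residual subset of $\cX$ consists of weak mixing tori. The pairs
corresponding to any one such torus form a closed set that misses
$\cX_0$, and this set is therefore nowhere dense. By Baire's theorem
there are uncountably many weak mixing tori. \qed

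\section{Typical Systems}\label{sec:typ}

\subsection{Resonant Tori Are Exceptional}
Call a torus in $\T^n\times U$ \emph{visible} if its projection to
$\T^n$ has rank $n$ at some point. This is a $C^1$ open condition.

\begin{prop}\label{prop:neg}
  The set of $f$ such that $h+\eps f$ has a visible resonant torus for
  some $\eps>0$ is negligible, both in $\cB$ and in $\cB_0$.
\end{prop}

\begin{proof}
  Consider such a torus, and project the invariant measures of its
  subtori to $\T^n$. Each projection is carried by a set of Lebesgue
  measure zero, but by visibility their average is not. So they span
  an infinite dimensional space. Hence there are real trigonometric
  polynomials $G_0,\dots,G_n$ on $\T^n$, with rational coefficients,
  whose averages $\overline G_i(\theta)$ over the subtori are linearly
  independent modulo constants.

  Fix $k$, the $G_i$, a Diophantine constant, and a bound for the
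  inverse of the average $\overline A$ of $A(x)$. Fix also a compact
  set of values of $\eps$, $\omega$ and the chart, on which the
  independence holds. By Montel's theorem, countably many such choices
  cover all cases. For each choice, the corresponding functions $f$
  form a closed set $\mathcal F$.

  Let $f$ and $f'=f+\sum t_iG_i$ belong to $\mathcal F$, with $t$
  small and with nearby data. Put
  $\Delta=|\omega'-\omega|+|\eps'-\eps|$ and $P=\eps'f'-\eps f$. In
  the chart \eqref{eq:chart} of the first torus, the second has a
  linearizing parameterization $x\mapsto(x+u,w)$ with $u$ and $w$
  small in $C^{2n+2}$. Writing $\partial$ for the derivative along
  $\omega'$, we have
  \begin{align}
    \partial w&=-\partial_xP(x+u,w)+O(|w|^2),\label{eq:w}\\
    \omega'-\omega+\partial u&=A(x+u)w+O(|w|^2+|t|+\Delta).\label{eq:u}
  \end{align}
  Let $\|\cdot\|$ be the supremum norm. The $C^{2n+2}$ norm of a
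  product of two components of $w$ is
  $O(\|w\|\,\|w\|_{C^{2n+2}})=o(\|w\|)$. Since $\omega'$ is
  Diophantine modulo $k$, equation \eqref{eq:w} gives
  \[
    \|w-\overline w\|=O(|t|+\Delta)+o(\|w\|).
  \]
  Averaging \eqref{eq:u} over the subtori and inverting $\overline A$
  gives the same bound for $\overline w$. Thus
  $\|w\|=O(|t|+\Delta)$. Averaging \eqref{eq:w} now gives
  \[
    \Bigl\|\sum t_i\,\partial_\theta\overline G_i\Bigr\|
    =O(\Delta)+o(|t|).
  \]
  By independence, $|t|=O(\Delta)$.

  The intersection of $\mathcal F$ with a translate of the
  $(n+1)$-dimensional span of the $G_i$ is therefore a countable union
  of Lipschitz images of subsets of $k^\perp\times\R$. The latter
  space has dimension $n$, so the intersection has measure zero.
\end{proof}

\subsection{Admissible Tori in the Quasi-Convex Case}
Suppose that $h$ satisfies [H1] and is quasi-convex at some point.
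Changing the sign of the Hamiltonian if necessary, we assume that $A$
is positive on $\omega^\perp$. We look for admissible tori inside a
resonance. By [H1] and Lemma \ref{lem:dio}, there is a nearby point
$y^0$ at which $\nabla h$ is Diophantine modulo some $k$. After a
unimodular change of variables, $k=(1,0,\dots,0)$. Write
$\theta=x_1$ and $y=(J,I)\in\R\times\R^{n-1}$.

The resonant hypersurface $\partial_Jh=0$ is a graph $J=J^*(I)$. Let
$h^*(I)$, $\eta(I)>0$ and $W(\theta,I)$ be the restrictions to it of
$h$, $\partial_J^2h$ and $\overline f$. Let $\omega^*,A^*,v^*,B^*$ be
the quantities associated with $h^*$ at $I^0$. The matrix $A^*$ is a
Schur complement of $A$. So it is invertible, and it is positive on
$(\omega^*)^\perp$.

We make two assumptions on $f$. First, $W(\cdot,I^0)$ attains its
maximum at a single point, and this maximum is nondegenerate. Second,
\begin{equation}\label{eq:nu}
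  \partial_{v^*}\nu\neq\nu\quad\text{at }I^0,
\end{equation}
where $\nu(I)$ is the value of $(-\eta\,\partial_\theta^2W)^{1/2}$ at
the maximum point.

These conditions are open, and they fail only on a negligible subset
of $\cB$. Indeed, the first holds after adding almost any combination
of $\cos2\pi\theta$ and $\sin2\pi\theta$. The second then holds after
adding almost any such combination multiplied by
$v^*\cdot(I-I^0)$. If $h=\frac12|y|^2$ and $f\in\cB_0$, then $\nu$ is
constant and \eqref{eq:nu} is automatic. In that case the exceptional
set is negligible in $\cB_0$.

\begin{prop}\label{prop:sec}
  Under these assumptions, $h+\eps f$ has a visible admissible torus
  near $\{y=y^0\}$ for all small $\eps>0$.
\end{prop}

\begin{proof}
  Consider the pendulum $\frac12\eta(I)p^2+W(\theta,I)$ and its
  contractible orbits with energy $\max_\theta W-u$, for small $u>0$.
  Write their energy as $E(a,I)$, where $a$ is the enclosed area.
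  Their period has the classical form
  \[
    T=-\alpha(u,I)\log u+\beta(u,I),\qquad\alpha(0,I)=2/\nu(I),
  \]
  with $\alpha$ and $\beta$ analytic near $u=0$. We have $E_a=1/T$ and
  $E_{aa}=T_u/T^3<0$.

  Let a dot denote the derivative at $I=I^0$ in the direction
  $(\dot a,v^*)$, where $\dot a$ is determined by $\dot E_a=E_a$. The
  equation $\dot T=-T$ gives
  $\dot u/u=-\frac12(\dot\nu-\nu)T+O(1)$. Therefore
  \[
    \dot E_{aa}/E_{aa}=\tfrac12(\dot\nu-\nu)T+O(1)\qquad(u\to0).
  \]
  By \eqref{eq:nu}, we can fix $u$ so small that the quadratic form
  \begin{equation}\label{eq:form}
    B^*-(\dot E_{aa}/E_{aa})A^*
  \end{equation}
  is definite on $(\omega^*)^\perp$.

  Apply Lemma \ref{lem:av} at $y^0$ with $r=(\eps\|f\|)^{1/10}$, and
  put $J=J^*(I)+\sqrt\eps\,p$. Up to a remainder smaller than any
  power of $\eps$, the Hamiltonian depends on no angle but $\theta$
  and equals
  \[
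    h^*(I)+\eps\bigl(\tfrac12\eta(I)p^2+W(\theta,I)+O(\sqrt\eps)\bigr).
  \]
  This holds for bounded complex $p$, for $\theta$ in a fixed strip,
  and for $|I-I^0|<cr$. Introduce action-angle variables near the
  chosen orbit. They are holomorphic on a domain whose size is a power
  of $\eps$. The actions are $I_1=\sqrt\eps\,a$ and $I$, and the
  Hamiltonian becomes
  \[
    N(I_1,I)=h^*(I)+\eps E_\eps(I_1/\sqrt\eps,I),\qquad
    E_\eps=E+O(\sqrt\eps).
  \]
  Since $\sqrt\eps\,r^{-3}\to0$, we have $E_\eps\to E$ in $C^3$.
  Differentiating, we find
  $v=(\sqrt\eps(\dot a+o(1)),\,v^*+o(1))$ and
  \[
    \omega\to(0,\omega^*),\qquad A\to\diag(E_{aa},A^*),\qquad
    B\to\diag(\dot E_{aa},B^*).
  \]
  Since $E_{aa}<0$ and $n\geq3$, the limits satisfy [H1] and [H2]. On
  a null vector $(\xi_1,\xi')$, the limit of $B$ equals the form
  \eqref{eq:form} evaluated at $\xi'\neq0$. This proves [H3].

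  Lemmas \ref{lem:dio} and \ref{lem:KAM}, with $\rho$ a large power of
  $\eps$, now give an admissible torus of $h+\eps f$. Its projection
  to $\T^n$ has rank $n$ away from the turning points of the pendulum.
\end{proof}

\subsection{Proof of Theorems \ref{thm:typ} and \ref{thm:pot}}
Suppose that $h$ satisfies [H1]--[H3] at $y^0$. Then for every $f$,
Lemmas \ref{lem:dio} and \ref{lem:KAM} give admissible tori of
$h+\eps f$ that converge to $\{y=y^0\}$ in $C^\infty$ as $\eps\to0$.
They are graphs, so they are visible. In the quasi-convex case,
Proposition \ref{prop:sec} gives visible admissible tori for $f$
outside a negligible set.

Remove also the negligible set of Proposition \ref{prop:neg}. Then a
neighborhood of each of these tori contains no resonant torus, and
Theorem \ref{thm:dich} gives Theorem \ref{thm:typ}.

The same argument applies to $h=\frac12|y|^2$ and $f\in\cB_0$. Up to a
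constant change of time, the map $y\mapsto y/\sqrt\eps$ conjugates the
flow of $\frac12|y|^2+\eps f$ to that of $\frac12|y|^2+f$. Our tori go
to tori with energy of order $1/\eps$. This proves Theorem
\ref{thm:pot}. \qed

\section{Final Comments}

The existence of times $t_j\to\infty$ with $T^{t_j}\to\mathrm{id}$ is
a $G_\delta$ condition that holds on $\cX_0$. Our tori can therefore
be taken rigid. Their spectrum on the orthogonal complement of the
constants is then purely singular continuous. We obtain no strongly
mixing tori, and we do not claim that the tori are analytic.

Two cases of Kolmogorov's question are not settled here. The first is
that of two degrees of freedom, where $\omega^\perp$ is a line and
[H2] cannot hold. The second concerns quasi-convex $h$. There our tori
lie inside a resonance and are not deformations of the unperturbed
tori. We do not know whether a typical analytic quasi-convex system
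has weak mixing tori that are graphs over $\T^n$.

\end{document}
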